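\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\Im}{\mathop{\rm Im}\nolimits}
\renewcommand{\Re}{\mathop{\rm Re}\nolimits}
\newcommand{\sech}{\mathop{\rm sech}\nolimits}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\im}{{\rm i}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\bw}{{\mathbf w}}
\newcommand{\bv}{{\mathbf v}}
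\numberwithin{equation}{section}

\begin{document}

\title{On asymptotic stability of harmonic maps with a gap eigenvalue on the hyperbolic plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the equivariant harmonic maps $Q_\lambda$ from the hyperbolic plane to the sphere are asymptotically stable in the energy space, under the equivariant wave map flow, for all $\lambda$ outside a locally finite set. The same holds for static equivariant Yang--Mills fields on $\mathbb H^4$. The results of Lawrie, Oh and Shahshahani cover a bounded range of $\lambda$, where the linearization has no eigenvalues. For large $\lambda$ there is an eigenvalue, and it loses energy through its $N$-th harmonic, with $N\to\infty$ as $\lambda\to\infty$. For localized data we obtain the sharp decay rate $t^{-1/(2N-2)}$. No Fermi golden rule is assumed. By the Hamiltonian structure, the damping coefficient is the square of an analytic function. We show for every $N$ that this function is not identically zero, by continuing it to the second sheet of the resolvent.
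\end{abstract}

\section{Introduction}

We consider the wave equation
\begin{equation}\label{eq:main}
\psi_{tt}-\psi_{rr}-\coth r\,\psi_r+\frac{f(\psi)}{\sinh^2r}=0,\qquad f=gg',\qquad (t,r)\in\R\times(0,\infty).
\end{equation}
For $g(\psi)=k\sin\psi$ it describes $k$-equivariant wave maps from $\R\times\mathbb H^2$ to $\mathbb S^2$. For $g(\psi)=\psi(2-\psi)$ it describes equivariant $SU(2)$ Yang--Mills fields on $\R\times\mathbb H^4$. In both cases there is a family of finite energy stationary solutions $Q_\lambda$, $\lambda\ge0$. The parameter measures how much of the target is covered. It is fixed by the value of $\psi$ at $r=\infty$, which the flow preserves.

The stability problem for $Q_\lambda$ was posed by Lawrie, Oh and Shahshahani. In \cite{LOS1} they proved asymptotic stability for $k=1$ and $\lambda<\sqrt{15/8}$. In \cite{LOS2} they treated $k\ge2$ and the Yang--Mills equation, when the image of $Q_\lambda$ lies in a geodesically convex part of the target. They also discovered that for large $\lambda$ the linearization has an eigenvalue $\mu^2$ in the spectral gap $(0,1/4)$, and that $\mu\to0$ as $\lambda\to\infty$. The linearized equation then has time periodic solutions. They left open whether $Q_\lambda$ is still asymptotically stable, and they pointed to the eigenvalue as evidence for metastable states, that is, solutions with anomalously slow decay. To our knowledge neither question has been answered for any $\lambda$ at which the eigenvalue is present. Here we answer both, for all $\lambda$ outside a locally finite set.

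The mechanism is the nonlinear Fermi golden rule (FGR), which goes back to Sigal \cite{Si}, Buslaev and Perelman \cite{BP}, and Soffer and Weinstein \cite{SW}. If $N\mu$ is the first multiple of $\mu$ above $1/2$, then the $N$-th harmonic of the oscillation radiates. For large $N$ the coefficient which measures the loss of energy results from a long recursion, and even its sign is not evident, see \cite{GS}. Our starting point is the idea of Cuccagna \cite{Cu1,Cu2}, and of Bambusi and Cuccagna \cite{BC}, that in a Hamiltonian system this coefficient is a square for every $N$. In \cite{Cu2} this is proved with the Darboux theorem and Birkhoff normal forms. We use the shorter form of the argument due to Cuccagna and Maeda \cite{CM2}, in which the changes of variables are replaced by an approximately invariant symplectic manifold, called a refined profile.

In these papers it is a hypothesis that the square is not zero, although \cite{BC} shows that it holds for generic nonlinearities. For specific equations it has been checked at low orders. Examples are the $\phi^4$ kink \cite{KMM} and, with the help of a computer, the abelian Higgs vortex \cite{LPPSS1,LPPSS2}. For further references see \cite{CM1,CLY}. The rate $t^{-1/(2N-2)}$ is known for other equations under the FGR hypothesis, see \cite{SW,GS,LLY}.

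Three difficulties have to be overcome for \eqref{eq:main}. The main one is that the nonlinearity is fixed by the geometry, while all orders $N\ge2$ occur. So there are infinitely many coefficients to examine, and no explicit formula for them. They depend analytically on the parameter. Analyticity is noted in \cite{CM1} and is used at the third order in \cite{CM3}, but it helps only if one can find a point where the coefficient is computable. We find such a point outside the range where the eigenvalue exists. As $\lambda$ decreases, the eigenvalue reaches the threshold, passes to the second sheet of the resolvent, and there returns to frequency $0$ at $\lambda=1$. We continue all the lower harmonics along with it. Near $\lambda=1$ the recursion reduces to a scalar quadratic recursion with positive coefficients, in which nothing can cancel.

The second difficulty is that this continuation requires control of the spectral curve along its whole length, while \cite{LOS1,LOS2} concern mainly small and large $\lambda$. We use the factorization of the linearization which comes from the Bogomolny equation, familiar in the Euclidean case from \cite{RS}. Exchanging the factors gives a potential which is monotone in $\lambda$, and this remains useful on the second sheet.

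The third difficulty is that \eqref{eq:main} is energy critical at $r=0$. We regard the nonlinearity as a small time dependent inverse square potential, and we use resolvent estimates with the critical weight $1/r$, as in \cite{BPST}. No Strichartz estimates are needed, and all values of $k$ are treated together.

\subsection{Statement of the main results}

Throughout the paper we are in one of the following two cases.
\begin{itemize}
\item[(WM)] $g(\psi)=k\sin\psi$ with $k\ge1$ an integer, and $Q_\lambda=2\arctan\big(\lambda^k\tanh^k\frac r2\big)$.
\item[(YM)] $g(\psi)=\psi(2-\psi)$, $k=2$, and $Q_\lambda=2\lambda^2\tanh^2\frac r2\,\big/\big(1+\lambda^2\tanh^2\frac r2\big)$.
\end{itemize}
The energy space $\cH_0$ is the completion of $C_c^\infty(0,\infty)^2$ in the norm
\[
\|(u_1,u_2)\|_{\cH_0}^2=\int_0^\infty\Big((u_1')^2+\frac{u_1^2}{\sinh^2r}+u_2^2\Big)\sinh r\,dr .
\]
We write $\mathbf u=(\psi-Q_\lambda,\psi_t)$. We will show in Proposition \ref{prop:spectrum} that there is a $\lambda_*\ge1$ such that the linearization at $Q_\lambda$ has no eigenvalue for $\lambda\le\lambda_*$, and exactly one eigenvalue $\mu^2$ for $\lambda>\lambda_*$. The frequency $\mu=\mu(\lambda)$ decreases from $1/2$ to $0$.

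\begin{theorem}\label{thm:1}
There is a set $\cB\subset[\lambda_*,\infty)$, with finitely many points in each bounded interval, such that for every $\lambda\in[0,\infty)\setminus\cB$ there are $\epsilon_0,C>0$ with the following property. If $\epsilon:=\|\mathbf u(0)\|_{\cH_0}<\epsilon_0$, then \eqref{eq:main} has a unique global solution with $\mathbf u\in C(\R,\cH_0)$, and $\|\mathbf u(t)\|_{\cH_0}\le C\epsilon$. Moreover there are solutions $u^\pm$ of
\begin{equation}\label{eq:free}
u_{tt}-u_{rr}-\coth r\,u_r+\frac{k^2}{\sinh^2r}u=0,
\end{equation}
with data in $\cH_0$, such that
\begin{equation}\label{eq:scatt}
\lim_{t\to\pm\infty}\|\mathbf u(t)-(u^\pm(t),u^\pm_t(t))\|_{\cH_0}=0 .
\end{equation}
\end{theorem}

For $\lambda>\lambda_*$, $\lambda\notin\cB$, there is an integer $N\ge2$ with
\begin{equation}\label{eq:N}
(N-1)\mu<1/2<N\mu .
\end{equation}
Let $A(t)$ be the $\cH_0$ norm of the spectral projection of $\mathbf u(t)$ associated to the eigenvalue $\mu^2$.

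\begin{theorem}\label{thm:2}
Let $\lambda>\lambda_*$, $\lambda\notin\cB$ and $c_0>0$. There are $\epsilon_0,C>0$ such that, if $\epsilon:=\|e^r\mathbf u(0)\|_{\cH_0}<\epsilon_0$, then for $t\ge0$
\[
A(t)\le C\epsilon\,(1+\epsilon^{2N-2}t)^{-\frac1{2N-2}} .
\]
If in addition $A(0)\ge c_0\epsilon$, then for $t\ge0$
\[
A(t)\ge C^{-1}\epsilon\,(1+\epsilon^{2N-2}t)^{-\frac1{2N-2}} .
\]
\end{theorem}

\begin{remark}
Since $N\to\infty$ as $\lambda\to\infty$, smooth compactly supported perturbations of $Q_\lambda$ can relax with arbitrarily small exponents. These are the metastable states anticipated in \cite{LOS2}.
\end{remark}

\begin{remark}
The set $\cB$ consists of $\lambda_*$, of the values at which $1/(2\mu)$ is an integer, and of the zeros of the coefficient $\Gamma$ in \eqref{eq:Gamma}. We do not know whether $\Gamma$ has any zeros. We do not prove asymptotic stability for $\lambda\in\cB$, and we do not consider perturbations which break the equivariance.
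\end{remark}

The proof is organized as follows. In Section \ref{sec:lin} we determine the spectral curve, and in Section \ref{sec:flow} we prove the linear estimates. In Section \ref{sec:normal} we construct the normal form and the coordinates adapted to it. In Section \ref{sec:disp} we show that the damping coefficient $\Gamma$ is a square, and we prove both theorems when $\Gamma\neq0$. In Section \ref{sec:FGR} we prove that the zeros of $\Gamma$ form a locally finite set.

Our notation is the following. Unless stated otherwise, $L^2$, $H^1_0$ and $H^{-1}$ refer to $(0,\infty)$ with the measure $dr$, and $\langle u,v\rangle=\int_0^\infty uv\,dr$, without complex conjugation. We set $\rho=\sinh r$ and $m(r)=\min(r,1)$. We write $a\lesssim b$ if $a\le Cb$, where $C$ may depend on $g$ and $\lambda$, and $a\approx b$ if $a\lesssim b\lesssim a$.

\section{Linearization and set up}\label{sec:lin}

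Set $w=\rho^{1/2}(\psi-Q_\lambda)$ and $\bw=(w,w_t)$. By Hardy's inequality, multiplication by $\rho^{1/2}$ is an isomorphism of $\cH_0$ onto $\cH:=H^1_0\times L^2$, and
\begin{equation}\label{eq:hardy}
\|\rho^{-1/2}w\|_{L^\infty}+\|w/r\|_{L^2}\lesssim\|w\|_{H^1}.
\end{equation}
Writing $Q=Q_\lambda$, equation \eqref{eq:main} becomes
\begin{equation}\label{eq:w}
w_{tt}+\cL w+\cN(w)=0,
\end{equation}
where
\begin{align*}
&\cL=-\partial_r^2+\tfrac14+U,\qquad U=\rho^{-2}\big(f'(Q)-\tfrac14\big),\\
&\cN(w)=\rho^{-3/2}\big[f(Q+\rho^{-1/2}w)-f(Q)-f'(Q)\rho^{-1/2}w\big].
\end{align*}
We have $U=(k^2-\frac14)r^{-2}+O(1)$ near $0$ and $U=O(e^{-2r})$ near $\infty$. The operator $\cL$ is selfadjoint with form domain $H^1_0$, and its essential spectrum is $[1/4,\infty)$. We say that $1/4$ is a resonance if $\cL y=y/4$ has a nonzero bounded solution. We write $\cL_0$ for the operator with $\lambda=0$. It corresponds to \eqref{eq:free}.

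For $w,\tilde w$ in the unit ball of $H^1_0$ we have, by \eqref{eq:hardy},
\begin{equation}\label{eq:Nbounds}
\begin{aligned}
&|\cN(w)-\cN(\tilde w)|\lesssim(\|w\|_{H^1}+\|\tilde w\|_{H^1})\,\rho^{-2}|w-\tilde w|,\\
&|\cN(w)-\cN(\tilde w)-\cN'(\tilde w)(w-\tilde w)|\lesssim\rho^{-5/2}|w-\tilde w|^2 .
\end{aligned}
\end{equation}
The energy
\[
E(\bw)=\tfrac12\|w_2\|_{L^2}^2+\tfrac12\langle\cL w_1,w_1\rangle+\int_0^1\langle\cN(sw_1),w_1\rangle\,ds
\]
is smooth on $\cH$. Equation \eqref{eq:w} reads $\dot\bw=\cX(\bw)$, with
\[
\cX(\bw)=\cA\bw-(0,\cN(w_1)),\qquad\cA\bw=(w_2,-\cL w_1).
\]
It is Hamiltonian for the symplectic form $\Omega(\bv,\bw)=\langle v_1,w_2\rangle-\langle v_2,w_1\rangle$, that is,
\begin{equation}\label{eq:ham}
dE(\bw)\bv=\Omega(\cX(\bw),\bv).
\end{equation}

\begin{proposition}\label{prop:spectrum}
For all $\lambda\ge0$ we have $\langle\cL w,w\rangle\approx\|w\|_{H^1}^2$. There is a $\lambda_*\ge1$ such that the following facts hold.
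\begin{itemize}
\item[(1)] The point $1/4$ is a resonance if and only if $\lambda=\lambda_*$.
\item[(2)] For $\lambda\le\lambda_*$ there are no eigenvalues. For $\lambda>\lambda_*$ there is exactly one eigenvalue $\mu^2$, and it is simple.
\item[(3)] The map $\lambda\mapsto\mu$ is a decreasing homeomorphism of $(\lambda_*,\infty)$ onto $(0,1/2)$.
\end{itemize}
\end{proposition}

For the proof we use the variable $x=-\log\tanh\frac r2\in(0,\infty)$. Then $\rho=1/\sinh x$ and $dx=-dr/\rho$, and $x\to0$ corresponds to $r\to\infty$. For $\lambda=e^L$ we have $Q_\lambda=q(x-L)$, where $q(x)=2\arctan e^{-kx}$ in case (WM) and $q(x)=1-\tanh x$ in case (YM). Set $\ell=k$ in case (WM) and $\ell=1$ in case (YM). Then
\begin{equation}\label{eq:pW}
\begin{aligned}
&p:=-q'=g(q)=p(0)\sech^{k/\ell}(\ell x),\qquad W:=-p'/p=k\tanh(\ell x),\\
&f'(q)=W^2-W'=k^2-k(k+\ell)\sech^2(\ell x).
\end{aligned}
\end{equation}
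We write $q_L,p_L,W_L$ for the translates $q(\cdot-L)$ and so on. A computation gives $(\cL-\zeta)(\rho^{1/2}u)=\rho^{-3/2}T_{L,\zeta}u$, where
\[
T_{L,\zeta}=-\partial_x^2+f'(q_L)-\frac{\zeta}{\sinh^2x}.
\]

We single out two solutions of $T_{L,\zeta}u=0$. Let $\varphi=\varphi(x;L,\zeta)$ be the one with $\varphi/p_L\to1$ as $x\to\infty$. In particular $\varphi=p_L$ when $\zeta=0$. For $\zeta=\beta(1-\beta)$ and $\Re\beta>-1/2$, let $\chi$ be the Frobenius solution
\[
\chi(x;L,\beta)=x^\beta\Big(1+\sum_{j\ge2}\chi_jx^j\Big)\quad\text{near }x=0 .
\]
The term $j=1$ can be omitted because the potential has no term in $1/x$. The recursion for $\chi_j$ involves division by $j(j+2\beta-1)$, which is not zero for $j\ge2$. Hence $\varphi$, $\chi$ and the Wronskian
\begin{equation}\label{eq:Wr}
\cW(L,\beta):=\varphi\chi'-\varphi'\chi=\lim_{x\to\infty}p_L\,(\chi'+W_L\chi)
\end{equation}
are holomorphic in the parameters, for $\Re\beta>-1/2$ and $L$ near $\R$. The values $\Re\beta<1/2$ form the second sheet.

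\begin{lemma}\label{lem:curve}
For each $\alpha\in(0,1)$ there is exactly one $L(\alpha)\in\R$ with $\cW(L(\alpha),\alpha)=0$. The function $L(\alpha)$ is nonnegative and real analytic, and $\chi(\cdot\,;L(\alpha),\alpha)>0$.
\end{lemma}

\begin{proof}
Fix $\alpha$ and $\zeta=\alpha(1-\alpha)>0$, and write $\chi_L,\varphi_L$ for the two solutions. If $T_{L,\zeta}u=0$, then
\begin{equation}\label{eq:first}
\big(p_L(u'+W_Lu)\big)'=-\zeta\,p_Lu/\sinh^2x .
\end{equation}
It follows that $\tilde u:=\sinh x\,(u'+W_Lu)$ solves $\tilde u''=V_L\tilde u$, where
\[
V_L=1+W_L^2+W_L'+2W_L\coth x-\zeta/\sinh^2x ,
\]
and that $\tilde\varphi_L\tilde\chi_L'-\tilde\varphi_L'\tilde\chi_L=\zeta\,\cW(L,\alpha)$. Since $W'=k\ell-\frac\ell kW^2$ and $k-\ell\in\{0,1\}$, we have
\begin{equation}\label{eq:mono}
\partial_LV_L=-2W_L'\big[(1-\tfrac\ell k)W_L+\coth x\big]<0 .
\end{equation}
Near $0$ we have $\tilde\chi_L=\alpha x^\alpha(1+O(x))$. Near $\infty$, \eqref{eq:first} gives $\tilde\varphi_L=O(e^{-(k+1)x})$. Both expansions can be differentiated.

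We use Sturm's comparison theorem in the following form. Suppose $y_i''=V^{(i)}y_i$ with $V^{(1)}>V^{(2)}$. Suppose that $y_1\ne0$ in an open interval, and that at each end either $y_1$ has a regular zero or the Wronskian of $y_1,y_2$ tends to $0$. Then $y_2$ vanishes in the interval. The condition at $x=0$ holds for any two functions of the form $cx^\alpha(1+O(x))$, because $\alpha>0$.

Consider first the limit equation $L=\infty$, in which $W_L$ is replaced by $-k$. Comparison with $x^\alpha$ shows that $\chi_\infty>0$. By the analogue of \eqref{eq:first}, the function $e^{kx}(\chi_\infty'-k\chi_\infty)$ has derivative $-\zeta e^{kx}\chi_\infty/\sinh^2x<0$. It is positive near $0$. If it were always positive, then $\chi_\infty\gtrsim e^{kx}$ for large $x$, so its derivative would be $\le-c<0$ there, which is absurd. Hence $\tilde\chi_\infty$ has exactly one zero, where it changes sign. The same formula shows that $\tilde\chi_\infty$ and $\tilde\chi_\infty'$ are $O(xe^{(k-1)x})$ near $\infty$.

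By \eqref{eq:mono} we have $V_L>V_\infty$. So every bounded nodal interval of $\tilde\chi_L$ contains a zero of $\tilde\chi_\infty$, and $\tilde\chi_L$ has at most one zero. If $\cW(L,\alpha)=0$, then $\tilde\chi_L$ is a multiple of $\tilde\varphi_L$, and the comparison applies also to the unbounded nodal interval. In that case $\tilde\chi_L>0$ everywhere. Then $\chi_L/p_L$ increases, so $\chi_L>0$ and $\varphi_L=c\chi_L$ with $c>0$.

For $L=0$ we have $V_0>-\zeta/x^2$. Comparison with $x^\alpha$ gives $\tilde\chi_0>0$, so $\cW(0,\alpha)\ge0$ by \eqref{eq:Wr}. As $L\to\infty$ we have $\tilde\chi_L\to\tilde\chi_\infty$ pointwise. So for large $L$ the function $\tilde\chi_L$ changes sign exactly once, and $\cW(L,\alpha)<0$. Therefore $\cW(\cdot,\alpha)$ has a zero in $[0,\infty)$.

Now let $L_0\in\R$ be any zero. The Wronskian $\tilde\varphi_L\tilde\chi_{L_0}'-\tilde\varphi_L'\tilde\chi_{L_0}$ tends to $0$ at infinity. It tends to $\zeta\cW(L,\alpha)$ at $0$, because $\tilde\chi_L-\tilde\chi_{L_0}=O(x^{\alpha+1})$ while $\tilde\varphi_L$ and $x\tilde\varphi_L'$ are bounded. Hence
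\[
\zeta\,\cW(L,\alpha)=\int_0^\infty(V_L-V_{L_0})\tilde\varphi_L\tilde\chi_{L_0}\,dx,\qquad
\zeta\,\partial_L\cW(L_0,\alpha)=c\int_0^\infty\partial_LV_{L_0}\,\tilde\chi_{L_0}^2\,dx<0 .
\]
The derivative is negative at every zero, so the zero is unique. Analyticity follows from the implicit function theorem.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:spectrum}]
There are no eigenvalues in $[1/4,\infty)$, because $U$ decays exponentially. If $\lambda=0$, then $U>0$. So $\cL_0\ge1/4$, and the solution of $\cL_0y=y/4$ which behaves like $r^{k+1/2}$ at $0$ is convex and unbounded. This settles the case $\lambda=0$.

Let $\lambda=e^L$. We have $\cL\ge0$, since $T_{L,0}=(-\partial_x+W_L)(\partial_x+W_L)$. For $\alpha\in[1/2,1]$, up to constant factors, $\rho^{1/2}\chi\sim e^{-(\alpha-1/2)r}$ as $r\to\infty$ and $\rho^{1/2}\varphi\sim r^{k+1/2}$ as $r\to0$. So $\cW(L,\alpha)=0$ if and only if $\alpha(1-\alpha)$ is an eigenvalue (for $\alpha>1/2$) or a resonance (for $\alpha=1/2$). Since $\cW(L,1)=p(L)>0$, zero is not an eigenvalue. Together with $\cL\ge-\partial_r^2-C$, this gives the first claim.

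The function $L(\alpha)$ is injective on $[1/2,1)$. Otherwise $\cL$ would have two positive bounded solutions with different spectral parameters, at least one of them decaying exponentially, and they would be orthogonal. By $\cW(L,1)\ne0$ and $L(\alpha)\ge0$ we have $L(\alpha)\to\infty$ as $\alpha\to1$. So $L(\alpha)$ increases on $[1/2,1)$. Claims (1)--(3) follow, with $\lambda_*=e^{L(1/2)}$ and with $\mu^2=\alpha(1-\alpha)$ for $\lambda=e^{L(\alpha)}$.
\end{proof}

\section{Some facts on the linearized flow}\label{sec:flow}

Let $\lambda\ne\lambda_*$. If $\lambda>\lambda_*$, we denote by $\xi$ a real normalized eigenfunction of $\cL$ and set $P_c=1-\langle\cdot,\xi\rangle\xi$. Otherwise $P_c=1$. On pairs, $P_c$ acts componentwise. We set $R(\zeta)=(\cL-\zeta)^{-1}P_c$. For a small $\delta\in(0,1/4)$ we use the mutually dual norms
\[
\|w\|_X=\|r^{-1}e^{-\delta r}w\|_{L^2},\qquad\|F\|_{X^*}=\|re^{\delta r}F\|_{L^2}.
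\]
Then $H^1_0\subset X$, $X^*\subset H^{-1}$ and $\|\rho^{-2}w\|_{X^*}\lesssim\|w\|_X$.

Write $\zeta=\frac14-\kappa^2$. Let $y_0$ be the solution of $\cL y=\zeta y$ with $y_0\sim r^{k+1/2}$ at $0$. Let $y_\infty$ be the Jost solution, with $y_\infty\sim e^{-\kappa r}$ at $\infty$, and set $D(\kappa)=y_\infty y_0'-y_\infty'y_0$. They are holomorphic for $\Re\kappa>-1$. For $\Re\kappa>0$ the kernel of $(\cL-\zeta)^{-1}$ is
\begin{equation}\label{eq:green}
y_0(r_<)\,y_\infty(r_>)/D(\kappa),\qquad r_<=\min(r,r'),\quad r_>=\max(r,r').
\end{equation}

\begin{lemma}\label{lem:res}
If $\delta$ is small, then $R(\frac14-\kappa^2)$ extends from $\Re\kappa>0$ to a bounded holomorphic function on the strip $|\Re\kappa|<\delta$, with values in the bounded operators from $X^*$ to $X$.
\end{lemma}

\begin{proof}
Let $|\Re\kappa|\le1/2$ and $h=(1+|\kappa|)^{-1}$. On $(0,h]$ the equation is $y''=[(k^2-\frac14)r^{-2}+O(h^{-2})]y$. After rescaling by $h$, this is a bounded perturbation of an Euler equation on $(0,1]$. On $[h,\infty)$ we use the Volterra equations relative to $y''=\kappa^2y$, together with
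\[
|\kappa^{-1}\sinh\kappa s|\lesssim h(1+s)e^{|\Re\kappa|s},\qquad h\int_h^\infty(1+s)e^s|U(s)|\,ds\lesssim1 .
\]
Gronwall's inequality gives, uniformly in $\kappa$,
\begin{align*}
&|y_0|+r|y_0'|\lesssim r^{k+1/2},&&|y_\infty|+r|y_\infty'|\lesssim(r/h)^{1/2-k}&&(r\le h),\\
&|y_0|\lesssim h^{k-1/2}\,re^{|\Re\kappa|r},&&|y_\infty|\lesssim e^{-r\Re\kappa}&&(r\ge h).
\end{align*}
In particular $|D|\lesssim h^{k-1/2}$. We also get $y_0'=(k+\frac12)r^{k-1/2}(1+O(r^2/h^2))$ for $r\le h$.

Let $\kappa=-\im\tau$ with $\tau\ne0$ real. Then $y_0$ is real, and $|D|^2$ is the limit at infinity of $(y_0')^2+\tau^2y_0^2$. The logarithmic derivative of this quantity is at most $|U|/|\tau|$ in absolute value. Integrating from $r=ch$, with $c$ small and fixed, we find that $D\ne0$, and that $|D|\gtrsim h^{k-1/2}$ for $|\tau|\ge1$. Also $D(0)\ne0$, because $\lambda\ne\lambda_*$.

So the bounded holomorphic function $(\kappa+2)^{k-1/2}D(\kappa)$ is bounded away from $0$ on the imaginary axis. By Cauchy's estimate the same is true for $|\Re\kappa|<\delta$, if $\delta$ is small. There the kernel \eqref{eq:green} is $O(r_<e^{\delta(r+r')})$. After multiplication by the weights it is $O(1/r_>)$, and this kernel is bounded on $L^2$ by Hardy's inequality. Finally we subtract the contribution of the eigenvalue, which is bounded and holomorphic in the strip if $2\delta<\sqrt{1/4-\mu^2}$.
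\end{proof}

We introduce two Hilbert spaces of pairs, $\cH_-$ and $\cH_+$, with norms
\[
\|\bv\|_-^2=\|v_1\|_X^2+\|\cL^{-1}v_2\|_X^2,\qquad\|\bv\|_+^2=\|\cL v_1\|_{X^*}^2+\|v_2\|_{X^*}^2 ,
\]
where $v_1\in H^1_0$ in the second case. We have $\|\bv\|_-\lesssim\|\bv\|_\cH$ and $|\Omega(\bv,\bw)|\le\|\bv\|_-\|\bw\|_+$. The group $e^{t\cA}$ is bounded on $\cH$ and on $L^2\times H^{-1}$. Duhamel integrals are understood in the latter space.

\begin{lemma}\label{lem:lin}
The following facts hold for integers $n\ge j\ge0$.
\begin{itemize}
\item[(1)] $\|e^{t\cA}P_c\bv\|_{L^2(\R,\cH_-)}\lesssim\|\bv\|_\cH$.
\item[(2)] If $\mathbf B(t)$ is supported in $[j,j+1]$, then
\[
\Big\|\int_0^te^{(t-s)\cA}P_c\mathbf B(s)\,ds\Big\|_{L^2([n,n+1],\cH_-)}\lesssim(1+n-j)^{-3/2}\|\mathbf B\|_{L^2(\R,\cH_+)}.
\]
\item[(3)] $\|e^{t\cA}P_c\bv\|_{L^2([n,n+1],\cH_-)}\lesssim(1+n)^{-3/2}\|e^{3\delta r/2}\bv\|_\cH$.
\end{itemize}
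\end{lemma}

\begin{proof}
(1) We use Kato's theorem \cite{Ka}: if $B$ is selfadjoint, $S$ is bounded, and $\|S1_J(B)\|^2\le C|J|$ for all intervals $J$, then $\int\|Se^{\im tB}v\|^2dt\le2\pi C\|v\|^2$. Take $B=\sqrt\cL$ and $S=r^{-1}e^{-\delta r}B^{-1}P_c$. The hypothesis follows from Stone's formula and Lemma \ref{lem:res}. We obtain $\|e^{\im tB}P_cv\|_{L^2(\R,X)}\lesssim\|v\|_{H^1}$, which gives (1).

(2) Let $\bv$ be the Duhamel integral, and $\hat\bv(\nu)=\int e^{\im\nu t}\bv\,dt$ for $\Im\nu>0$. With $\tilde R=R(\nu^2)\cL^{-1}=\nu^{-2}(R(\nu^2)-R(0))$ we have
\[
\hat v_1=R(\nu^2)\hat B_2-\im\nu\tilde R\,\cL\hat B_1,\qquad\cL^{-1}\hat v_2=-\im\nu\tilde R\hat B_2-\tilde R\,\cL\hat B_1 .
\]
Write this as $\hat\bv=M(\nu)\hat{\mathbf B}$. Near $(-\frac12,\frac12)$ the function $R(\nu^2)$ is holomorphic from $H^{-1}$ to $H^1_0$. This and Lemma \ref{lem:res} show that $M(\nu):\cH_+\to\cH_-$ is bounded and continuous for $0\le\Im\nu\le c$. So $\bv$ is obtained from $\mathbf B$ by the Fourier multiplier $M(\nu)$, $\nu\in\R$.

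Split $M=M_1+M_2$ by a smooth cutoff, with $M_1$ supported in $[-2,2]$ and $M_2=0$ on $[-1,1]$. The function $M_1$ is smooth except at $\pm1/2$, where it is a holomorphic function of $\sqrt{1/4-\nu^2}$. So its convolution kernel is $O((1+|t|)^{-3/2})$ in operator norm. By Cauchy's estimate, $M_2$ and $M_2''$ are bounded. For $n-j\le2$ we apply Plancherel's theorem to $M_2$. For $n-j\ge3$ we choose $h\in C_c^\infty(\R)$ with $h(t)=t^{-2}$ near $[n-j-1,n-j+1]$ and $\|\hat h\|_{L^1}\lesssim(n-j)^{-2}$. Multiplying the kernel of $M_2$ by $t^2h(t)$ does not change the result on $[n,n+1]$. The new multiplier is a constant times $\hat h*M_2''$, which is $O((n-j)^{-2})$.

(3) Let $v(t)$ be the first component of $e^{t\cA}P_c\bv$. Let $h(t)$ be smooth, with $h=0$ for $t\le0$ and $h=1$ for $t\ge1$. Then $(\partial_t^2+\cL)(hv)=2h'v_t+h''v$. By finite speed of propagation, the $X^*$ norm of the right hand side is $\lesssim\|e^{3\delta r/2}\bv\|_\cH$. We apply (2) for $n\ge1$, and (1) for $n=0$.
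\end{proof}

\begin{lemma}\label{lem:global}
If $\|\bw(0)\|_\cH\le\epsilon$ with $\epsilon$ small, then \eqref{eq:w} has a unique solution $\bw\in C(\R,\cH)$. It conserves $E$, and $\|\bw(t)\|_\cH\lesssim\epsilon$.
\end{lemma}

\begin{proof}
On a small ball of $\cH$ the energy is uniformly convex, and $E(\bw)\approx\|\bw\|_\cH^2$. Galerkin approximations therefore give a global weakly continuous solution with $\|\bw(t)\|_\cH\lesssim\epsilon$ and $E(\bw(t))\le E(\bw(0))$.

Let $d$ be the difference of two solutions which have the same data and stay in a ball of small radius $\epsilon_1$. By \eqref{eq:Nbounds}, $\|(\partial_t^2+\cL)d\|_{X^*}\lesssim\epsilon_1\|d\|_X$. Lemma \ref{lem:lin} (2), together with the ordinary differential equation for $\langle d,\xi\rangle$, gives $\|d\|_{L^2([0,1],X)}\lesssim\epsilon_1\|d\|_{L^2([0,1],X)}$. So $d=0$.

Uniqueness and time reversal turn the energy inequality into an equality. Weak continuity and uniform convexity then give strong continuity.
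\end{proof}

\section{Normal form and symplectic structure}\label{sec:normal}

In this section $\lambda>\lambda_*$ and \eqref{eq:N} holds. We decrease $\delta$ so that $2\delta<\sqrt{1/4-(N-1)^2\mu^2}$. Let $\cY=e^{-2\delta r}L^\infty$ and $\cD=\cL^{-1}\cY$. Then $\cD\times\cY\subset\cH_+$.

Locally uniformly in $\Re\kappa>0$ we have $|y_0|\lesssim m^{k+1/2}e^{r\Re\kappa}$ and $|y_\infty|\lesssim m^{1/2-k}e^{-r\Re\kappa}$. So $\xi\in\cD$. By \eqref{eq:green}, if $\Re\kappa>2\delta$ and $\zeta\ne\mu^2$, then $(\cL-\zeta)^{-1}$ maps $\cY$ into $m^{3/2}\cY$, and hence into $\cD$. By Cauchy's formula $R(\mu^2)$ also maps $\cY$ into $\cD$. Taking $\zeta=0$, and integrating $\phi''$ from infinity, we get
\begin{equation}\label{eq:D}
m^{-3/2}|\phi|+|\phi'|\lesssim e^{-2\delta r}\|\phi\|_\cD .
\end{equation}
In particular $\cN:\cD\to\cY$ is analytic.

For $z\in\C$ set $\Theta=z\partial_z-\bar z\partial_{\bar z}$.

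\begin{lemma}\label{lem:profile}
There are real functions $\phi_{jl}=\phi_{lj}\in\cD$, with $\phi_{10}=\xi$, and real numbers $c_j$, such that
\[
\phi(z)=\sum_{1\le j+l\le N}z^j\bar z^l\phi_{jl},\qquad\omega(z)^2=\mu^2+\sum_{3\le2j+1\le N}c_j|z|^{2j}
\]
satisfy, in $\cY$,
\begin{equation}\label{eq:profile}
(\cL-\omega^2\Theta^2)\phi+\cN(\phi)=(z^N+\bar z^N)G+O(|z|^{N+1}).
\end{equation}
Here $G=P_cG_N$, where $G_n$ is the coefficient of $z^n$ in $\cN\big(\sum_{j<n}z^j\phi_{j0}\big)$, and
\begin{equation}\label{eq:rec}
(\cL-n^2\mu^2)\phi_{n0}=-G_n\quad\text{for }2\le n\le N-1 .
\end{equation}
\end{lemma}

\begin{proof}
We use induction on $j+l$, and by symmetry we may take $j\ge l$. The coefficient of $z^j\bar z^l$ in the left hand side of \eqref{eq:profile} is
\[
\big(\cL-(j-l)^2\mu^2\big)\phi_{jl}+G_{jl}-(j-l)^2\sum_{1\le i\le l}c_i\phi_{j-i,l-i},
\]
where $G_{jl}\in\cY$ depends only on terms of lower degree. If $j-l\notin\{1,N\}$, then the $c_i$ which appear are already known, and we solve the homological equation by inverting the operator. If $j-l=1$, the term $c_l\xi$ appears for the first time. We choose $c_l$ so that the source is orthogonal to $\xi$, and apply $R(\mu^2)$. If $(j,l)=(N,0)$, we take for $\phi_{N0}$ the multiple of $\xi$ which cancels the component of $G_N$ along $\xi$.
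\end{proof}

Set $\Phi(z)=(\phi,-\im\omega\Theta\phi)$. It is real valued and smooth near $z=0$, with values in $\cD\times\cD$. We denote by $\Phi'$, $\Phi''$ its real differentials. For $v\in\C$ we have $\Phi'(0)v=(2\Re v\,\xi,\,2\mu\Im v\,\xi)$. So the restriction of $\Omega$ to the tangent plane $\Phi'(z)\C$ is nondegenerate for small $z$. We decompose
\begin{equation}\label{eq:decompX}
\cX(\Phi(z))=\Phi'(z)\tilde z+\cR(z),\qquad\Omega(\cR(z),\Phi'(z)v)=0\ \text{ for all }v\in\C .
\end{equation}
Thus $\tilde z=\tilde z(z)$ is the Hamiltonian vector field of $E$ restricted to the surface $\Phi(z)$. By \eqref{eq:profile},
\[
\cX(\Phi)-\Phi'(z)(-\im\omega z)=-(0,2\Re(z^N)G)+O(|z|^{N+1}).
\]
Since $(0,G)$ is $\Omega$-orthogonal to $\Phi'(0)\C$, it follows that
\begin{equation}\label{eq:R}
\tilde z=-\im\mu z+O(|z|^3),\qquad\cR(z)=-(0,2\Re(z^N)G)+O(|z|^{N+1}).
\end{equation}
The map $\cR$ is smooth with values in $\cD\times\cY$, so its expansion can be differentiated.

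Let $\bw$ be a solution as in Lemma \ref{lem:global}. It belongs to $C^1(\R,L^2\times H^{-1})$. By the implicit function theorem we can write
\begin{equation}\label{eq:coord}
\bw=\Phi(z)+\eta,\qquad\Omega(\eta,\Phi'(z)v)=0\ \text{ for all }v\in\C,
\end{equation}
with $z\in C^1(\R)$, $\eta=(\eta_1,\eta_2)$ and $|z|+\|\eta\|_\cH\lesssim\epsilon$. The orthogonality condition gives
\begin{equation}\label{eq:Pd}
\|(1-P_c)\eta\|_\cH\lesssim|z|\,\|\eta\|_-,\qquad\text{and so}\qquad A(t)\approx|z(t)| .
\end{equation}
The equation for $\eta$ is
\begin{equation}\label{eq:eta}
\dot\eta=\cA\eta-\big(0,\cN(\phi+\eta_1)-\cN(\phi)\big)+\mathbf S,\qquad\mathbf S=\cR(z)-\Phi'(z)(\dot z-\tilde z).
\end{equation}
From now on $Z=z^N$ and $\nu_0=N\mu$.

\begin{lemma}\label{lem:mod}
We have
\begin{align}
&|\dot z-\tilde z|\lesssim\epsilon\|\eta\|_-,\qquad|\dot Z+\im\nu_0Z|\lesssim\epsilon\,(|Z|+\|\eta\|_-),\label{eq:mod}\\
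&\frac d{dt}E(\Phi(z))=-2\nu_0\Im Z\,\langle\eta_1,G\rangle+O\big(\epsilon(|Z|^2+\|\eta\|_-^2)\big).\label{eq:dE}
\end{align}
\end{lemma}

\begin{proof}
Set $d=\dot z-\tilde z$, and write the equation as $\Phi'd+\dot\eta=\cR+\cX'(\Phi)\eta+\mathbf F$. By \eqref{eq:Nbounds} and \eqref{eq:D}, $|\Omega(\mathbf F,\Phi'v)|\lesssim|v|\,\|\eta\|_-^2$. We pair the equation with $\Phi'v$. Differentiating \eqref{eq:coord} gives $\Omega(\dot\eta,\Phi'v)=-\Omega(\eta,\Phi''(\dot z,v))$.

By \eqref{eq:ham} and the symmetry of $d^2E$, the operator $\cX'(\Phi)$ is skew for $\Omega$. So, differentiating \eqref{eq:decompX} in the direction $v$ and using \eqref{eq:coord},
\[
\Omega(\cX'(\Phi)\eta,\Phi'v)=-\Omega(\eta,\cX'(\Phi)\Phi'v)=-\Omega\big(\eta,\Phi''(\tilde z,v)+\cR'v\big).
\]
Therefore
\begin{equation}\label{eq:key}
\Omega(\Phi'd,\Phi'v)=-\Omega(\eta,\cR'v)+\Omega(\eta,\Phi''(d,v))+\Omega(\mathbf F,\Phi'v).
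\end{equation}
This gives $|d|\lesssim|z|^{N-1}\|\eta\|_-+\|\eta\|_-^2$, and \eqref{eq:mod} follows. Next, by \eqref{eq:ham} and \eqref{eq:decompX},
\[
\frac d{dt}E(\Phi(z))=\Omega(\Phi'\tilde z,\Phi'\dot z)=-\Omega(\Phi'd,\Phi'\tilde z).
\]
We apply \eqref{eq:key} with $v=\tilde z$. By \eqref{eq:R} we have $\cR'\tilde z=-(0,2\nu_0\Im Z\,G)+O(|z|^{N+1})$, and we obtain \eqref{eq:dE}.
\end{proof}

The same function $G$ drives the radiation in \eqref{eq:eta} and appears in the energy balance \eqref{eq:dE}. This is the consequence of the Hamiltonian structure which will produce a square.

\section{Dispersion}\label{sec:disp}

Under the assumptions of Section \ref{sec:normal}, set
\[
\Lambda=\langle R((\nu_0+\im0)^2)G,G\rangle,\qquad\Gamma=\Im\Lambda .
\]
The corresponding value of $\kappa$ is $-\im\tau$, with $\tau=\sqrt{\nu_0^2-1/4}$. There $y_0=\tau^{-1}\Im(\overline Dy_\infty)$, so the imaginary part of the kernel \eqref{eq:green} is $\tau|D|^{-2}y_0(r)y_0(r')$. Since $\langle\xi,y_0\rangle=0$, we get
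\begin{equation}\label{eq:Gamma}
\Gamma=\tau\,|D(-\im\tau)|^{-2}\,\langle G_N,y_0\rangle^2\ge0 .
\end{equation}
We define $\cB$ to be the set of those $\lambda\ge\lambda_*$ for which $\lambda=\lambda_*$, or $1/(2\mu)$ is an integer, or $\Gamma=0$. In this section $\lambda\notin\cB$. If $\lambda<\lambda_*$, we set $z=0$, $\Phi=0$, $\mathbf S=0$ and $\eta=\bw$. We consider only $t\ge0$, since the equation is reversible.

\begin{theorem}\label{thm:bounds}
If $\|\bw(0)\|_\cH\le\epsilon$ with $\epsilon$ small, then
\[
\|Z\|_{L^2(0,\infty)}+\|\eta\|_{L^2((0,\infty),\cH_-)}\lesssim\epsilon,\qquad\lim_{t\to\infty}z(t)=0 .
\]
\end{theorem}

The proof has three steps.
\begin{itemize}
\item[(i)] We bound $\eta$ by $Z$ and the initial data.
\item[(ii)] We extract the leading part of $\langle\eta_1,G\rangle$.
\item[(iii)] We substitute it in \eqref{eq:dE}.
\end{itemize}

\subsection{Step (i)}

Fix $T>0$. All constants will be independent of $T$. For a function $F$ on $[0,T]$, let $[F]$ be the sequence of its $L^2$ norms on $[n,n+1]\cap[0,T]$, $n\ge0$. We use convolution of sequences indexed by $n\ge0$, and we set
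\begin{gather*}
a=[Z],\qquad b=[\,\|\eta\|_-],\qquad K_n=(1+n)^{-5/4},\\
H=K*[\,\|e^{t\cA}P_c\eta(0)\|_-]+\epsilon K .
\end{gather*}
We have $K_0=1$ and $K*K\lesssim K$. By Lemma \ref{lem:lin} (1), $\|H\|_{\ell^2}\lesssim\epsilon$.

\begin{lemma}\label{lem:b}
We have $b\lesssim H+K*a$.
\end{lemma}

\begin{proof}
By \eqref{eq:Nbounds}, \eqref{eq:R}, \eqref{eq:eta} and \eqref{eq:mod},
\begin{equation}\label{eq:eta2}
\dot\eta=\cA\eta-(0,2\Re Z\,G)+\mathbf B,\qquad\|\mathbf B\|_+\lesssim\epsilon(|Z|+\|\eta\|_-).
\end{equation}
Lemma \ref{lem:lin} (2) and \eqref{eq:Pd} give $b\lesssim H+K*a+\epsilon K*b$. We iterate this inequality, using $K*K\lesssim K$ and $K*H\lesssim H$.
\end{proof}

This proves Theorem \ref{thm:bounds} for $\lambda<\lambda_*$.

\subsection{Steps (ii) and (iii): the Fermi golden rule}

\begin{lemma}\label{lem:e}
The function $e(t)=\langle\eta_1,G\rangle+2\Re(\Lambda Z)$ satisfies $[e]\lesssim H+\epsilon^{1/6}K*a$.
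\end{lemma}

\begin{proof}
Let $J(s)=\langle\cL^{-1/2}\sin(s\sqrt\cL)G,G\rangle$. By Lemma \ref{lem:lin} (3), $\|J\|_{L^2(n,n+1)}\lesssim(1+n)^{-3/2}$. Hence $J\in L^1$ and $\int_0^\infty e^{\im\nu_0s}J(s)\,ds=\Lambda$. Since $G=P_cG$, Duhamel's formula for \eqref{eq:eta2} gives
\[
[e]\lesssim H+\epsilon K*(a+b)+[e_1],\qquad e_1(t)=\int_0^tJ(s)Z(t-s)\,ds-\Lambda Z(t).
\]
Set $T_1=\epsilon^{-2/3}$. For $t\le T_1$ we have $|e_1(t)|\lesssim\epsilon^2\lesssim\epsilon(1+t)^{-5/4}$. For $t\ge T_1$ we write
\begin{align*}
e_1(t)={}&\int_0^{T_1}J(s)\big(Z(t-s)-e^{\im\nu_0s}Z(t)\big)\,ds\\
&+\int_{T_1}^tJ(s)Z(t-s)\,ds-Z(t)\int_{T_1}^\infty e^{\im\nu_0s}J(s)\,ds .
\end{align*}
By \eqref{eq:mod}, the first term is $O\big(\epsilon\int_{t-T_1}^t(|Z|+\|\eta\|_-)\big)$. So it contributes at most $C\epsilon T_1^{5/4}K*(a+b)$ to $[e_1]$. The other two terms contribute at most $CT_1^{-1/4}K*a$. Since $\epsilon T_1^{5/4}=T_1^{-1/4}=\epsilon^{1/6}$, we conclude by Lemma \ref{lem:b}.
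\end{proof}

\begin{lemma}\label{lem:ode}
The function $\cE=E(\Phi(z))-\Re(\Lambda Z^2)$ satisfies $\cE\approx|z|^2$ and
\begin{equation}\label{eq:ode}
\big|\dot\cE+2\nu_0\Gamma|z|^{2N}\big|\le\nu_0\Gamma|z|^{2N}+\sigma(t),
\end{equation}
where $\sigma\ge0$ does not depend on $T$, and
\begin{equation}\label{eq:sigma}
\int_{[n,n+1]\cap[0,T]}\sigma\,dt\lesssim H_n^2+\epsilon^{1/3}(K*a)_n^2 .
\end{equation}
\end{lemma}

\begin{proof}
We have $E(\Phi(z))=2\mu^2|z|^2+O(|z|^3)$, which gives the first claim. We substitute $\langle\eta_1,G\rangle=e-2\Re(\Lambda Z)$ in \eqref{eq:dE}, and use
\[
4\nu_0\Im Z\,\Re(\Lambda Z)=2\nu_0\Im(\Lambda Z^2)-2\nu_0\Gamma|Z|^2 .
\]
By \eqref{eq:mod}, the term $2\nu_0\Im(\Lambda Z^2)$ is the derivative of $\Re(\Lambda Z^2)$, up to an error of the type already present in \eqref{eq:dE}. Thus
\[
\dot\cE=-2\nu_0\Gamma|Z|^2+O\big(|Z||e|+\epsilon|Z|^2+\epsilon\|\eta\|_-^2\big).
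\]
Since $\Gamma>0$, we get \eqref{eq:ode} with $\sigma=C(e^2+\epsilon\|\eta\|_-^2)$. Lemmas \ref{lem:b} and \ref{lem:e} give \eqref{eq:sigma}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bounds}]
Integrating \eqref{eq:ode} on $[0,T]$, we get $\|a\|_{\ell^2}^2\lesssim\epsilon^2+\epsilon^{1/3}\|a\|_{\ell^2}^2$. So $\|a\|_{\ell^2}\lesssim\epsilon$, and Lemma \ref{lem:b} gives $\|b\|_{\ell^2}\lesssim\epsilon$. Now let $T\to\infty$. Since $\dot z$ is bounded and $z^N\in L^2$, we have $z(t)\to0$.
\end{proof}

\subsection{Scattering}

We prove \eqref{eq:scatt}. We may assume that $\delta$ is small enough for the results of Section \ref{sec:flow} to hold also for $\cL_0$. With $\Psi=Q+\rho^{-1/2}\phi(z(t))$, equation \eqref{eq:eta} reads
\begin{gather*}
\dot\eta_1=\eta_2+S_1,\qquad\dot\eta_2=\eta_1''-\tfrac14\eta_1-\cP_y(t,r,\eta_1)+S_2,\\
\cP(t,r,y)=\frac{y^2}{\rho^2}\Big(-\frac18+\int_0^1(1-s)f'(\Psi+s\rho^{-1/2}y)\,ds\Big).
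\end{gather*}
At $y=\eta_1$ we have $|\cP|+|y\cP_y|+m|\cP_r|\lesssim\rho^{-2}\eta_1^2$, by \eqref{eq:hardy} and \eqref{eq:D}. By Theorem \ref{thm:bounds} and \eqref{eq:mod}, $\mathbf S\in L^2((0,\infty),\cD\times\cY)$.

Let $\vartheta(r)=\int_0^re^{-3\delta s}ds$. Then
\begin{align*}
\frac d{dt}\int\vartheta\,\eta_2\eta_1'={}&-\frac12\int\vartheta'\big(\eta_2^2+(\eta_1')^2\big)+\int\Big(\frac18\vartheta'\eta_1^2+\vartheta'\cP+\vartheta\cP_r\Big)\\
&+\int\vartheta\,(S_2\eta_1'+S_1'\eta_2).
\end{align*}
To justify this identity, fix a smooth nondecreasing $\theta(r)$ with $\theta=0$ for $r\le1/2$ and $\theta=1$ for $r\ge1$. Away from $r=0$ we have a one dimensional wave equation with an $L^2$ source. So the identity holds, by mollification, for the weight $\theta(nr)\vartheta(r)$. Since $\vartheta(0)=0$, we can let $n\to\infty$ by dominated convergence.

The second integral on the right is $O(\|\eta_1\|_X^2)$. The third is estimated by the Cauchy--Schwarz inequality and \eqref{eq:D}. Integrating in time, we obtain
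\begin{equation}\label{eq:LE}
\int_0^\infty\!\!\int_0^\infty e^{-3\delta r}\big(\eta_1^2+(\eta_1')^2+\eta_2^2\big)\,dr\,dt\lesssim\epsilon^2 .
\end{equation}
The same computation and Lemma \ref{lem:lin} (1) give \eqref{eq:LE} for the solutions $\bv$ of $v_{tt}+\cL_0v=0$, with $\|\bv(0)\|_\cH^2$ on the right.

The pair $\theta\eta$ solves the latter system with source $(\theta S_1,F)$, where
\[
F=\theta S_2-2\theta'\eta_1'-\theta''\eta_1+O(\theta\rho^{-2}|\eta_1|).
\]
This source is supported in $r\ge1/2$. By Theorem \ref{thm:bounds} and \eqref{eq:LE}, its product with $e^{3\delta r/2}$ belongs to $L^2((0,\infty),\cH)$. We pair it with free solutions in the energy inner product of $\cL_0$, and use \eqref{eq:LE} for these solutions. This shows that the Duhamel integral converges in $\cH$. So there is a free solution $\bv^+$ with $\|\theta\eta(t)-\bv^+(t)\|_\cH\to0$.

Since $\Phi(z(t))\to0$, it remains to show that $\bw(t)\to0$ in $H^1(0,1)\times L^2(0,1)$. The density of $E$ is
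\[
\mathsf e=\tfrac12(w_t^2+w_r^2)+\tfrac18w^2+\cP^0(r,w),
\]
where $\cP^0$ is $\cP$ with $\Psi=Q$. Near $r=0$ we have $\cP^0\ge0$, because $f'(0)=k^2>1/4$ and $\epsilon$ is small. So $\cP^0\ge-Cw^2$ everywhere. The function
\[
I(t)=\int(1-\theta(r/2))\,\mathsf e\,dr=E-\int\theta(r/2)\,\mathsf e\,dr
\]
is Lipschitz, by the energy identity away from the origin. The function $\|w(t)\|_{L^2(0,2)}$ is Lipschitz too. By \eqref{eq:LE} and $z\to0$, the integrals of their absolute values over $[t,t+1]$ tend to $0$. Hence both functions tend to $0$, and the claim follows. This proves \eqref{eq:scatt} for every $\lambda\notin\cB$.

\subsection{Proof of Theorem \ref{thm:2}}

The estimates above hold with $\epsilon$ a fixed multiple of $\|e^r\mathbf u(0)\|_{\cH_0}$. Now $\|e^{3\delta r/2}\eta(0)\|_\cH\lesssim\epsilon$, so Lemma \ref{lem:lin} (3) gives $H\lesssim\epsilon K$. Set
\[
y(t)=\epsilon^2(1+\epsilon^{2N-2}t)^{-1/(N-1)} .
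\]
By \eqref{eq:Pd} we have to compare $\cE$ with $y$. We have $\int_t^\infty y^N=(N-1)y(t)$ and $y(t)\ge\epsilon^2/(1+t)$. For $s\le t$ we have $y(s)^{N/2}\le\frac{1+t}{1+s}\,y(t)^{N/2}$, which implies $K*y^{N/2}\lesssim y^{N/2}$. Let $M=\sup_{[0,T]}\cE/y$. Then \eqref{eq:sigma} gives
\begin{equation}\label{eq:tail}
\int_t^T\sigma\lesssim\big((1+t)^{-1/2}+\epsilon^{1/3}M^N\big)\,y(t).
\end{equation}

Suppose that $\epsilon^{1/3}M^N\le1$. For $t\le\epsilon^{2-2N}$ we have $\cE\lesssim\epsilon^2\lesssim y$. For $\epsilon^{2-2N}\le t\le T$, inequalities \eqref{eq:ode} and \eqref{eq:tail} give $\int_{t/2}^t\cE^N\lesssim(M+1)y(t)$. Since $1/t\le2y(t)^{N-1}$, there is an $s\in[t/2,t]$ with $\cE(s)\lesssim(M+1)^{1/N}y(t)$. Then
\[
\cE(t)\le\cE(s)+\int_s^t\sigma\lesssim(M+1)^{1/N}y(t).
\]
Thus $M\lesssim(M+1)^{1/N}$, and so $M\lesssim1$. By continuity in $T$, the bound $M\lesssim1$ holds for all $T$ if $\epsilon$ is small. This is the upper bound.

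For the lower bound set $P(t)=\int_t^\infty\sigma$. By \eqref{eq:tail}, given $c>0$, we have $P\le cy$ on $[t_0,\infty)$ if $t_0$ is large and $\epsilon$ is small. By \eqref{eq:R} and \eqref{eq:mod}, $|z(t)|=|z(0)|+O(\epsilon^2t)$. So for small $\epsilon$ we have $\cE(t)\ge2c_1\epsilon^2$ on $[0,t_0]$, where $c_1>0$ depends only on $c_0$.

Take $c<c_1$ and set $F=\cE-P$, so that $F(t_0)\ge c_1\epsilon^2$. As long as $F\ge P$, inequality \eqref{eq:ode} gives $\dot F\ge-CF^N$. Hence $F(t)^{1-N}\le(c_1\epsilon^2)^{1-N}+C(N-1)t$. This means that $F\ge c_2y$, with $c_2>0$ independent of $c$ and $t_0$. If we choose $c<c_2$, the inequality $F\ge P$ persists for all $t\ge t_0$. Therefore $\cE\gtrsim y$. \qed

\section{Nonvanishing of the Fermi golden rule coefficient}\label{sec:FGR}

It remains to prove that $\cB$ is locally finite. We parametrize $\lambda=e^{L(\alpha)}$ and $\mu^2=\alpha(1-\alpha)$ as in Lemma \ref{lem:curve}. Set
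\[
\alpha_n^\pm=\tfrac12\pm\tfrac12\sqrt{1-n^{-2}}.
\]
These are the solutions of $n\mu=1/2$. Condition \eqref{eq:N} says that $\alpha\in I_N:=(\alpha_{N-1}^+,\alpha_N^+)$. Since $\alpha_n^+\to1$ and $L(\alpha)\to\infty$ as $\alpha\to1$, the following result completes the proof of Theorem \ref{thm:1}.

\begin{theorem}\label{thm:FGR}
For every $N\ge2$, the coefficient $\Gamma$ has only finitely many zeros in $I_N$.
\end{theorem}

\subsection{Continuation to the second sheet}

Fix $N$. We work in the variable $x$, with the Banach spaces
\[
\mathcal U=m(x)^{-1/(2N)}e^{-kx}L^\infty,\qquad\mathcal V=m(x)^{-1/2}e^{-2kx}L^\infty .
\]
A product of at least $2$ and at most $N$ elements of $\mathcal U$ belongs to $\mathcal V$. Let $\Sigma$ be the strip $-\frac1{2N}<\Re\beta<1+\frac1{2N}$. For $\beta\in\Sigma$, $\zeta=\beta(1-\beta)$ and $L$ near $\R$, both exponents $\beta$ and $1-\beta$ at $x=0$ have real part greater than $-\frac1{2N}$. So, locally uniformly in the parameters,
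\[
|\varphi|\lesssim m^{-1/(2N)}e^{-kx},\qquad|\chi|\lesssim m^{-1/(2N)}e^{kx}.
\]
Hence $\varphi$ is holomorphic in $(L,\beta)$ with values in $\mathcal U$, and
\[
\mathcal G(L,\beta)h=\varphi(x)\int_0^x\chi h+\chi(x)\int_x^\infty\varphi h
\]
is holomorphic with values in the bounded operators from $\mathcal V$ to $\mathcal U$.

Let $\beta_n=\beta_n(\alpha)$ be the solution of $\beta_n(1-\beta_n)=n^2\alpha(1-\alpha)$ given by
\[
\beta_n(\alpha)=\tfrac12+n\sqrt{(\alpha-\alpha_n^+)(\alpha-\alpha_n^-)} .
\]
We take the branch which is holomorphic for $\Im\alpha>0$, continuous up to $\R$, and positive for $\alpha>\alpha_n^+$. This square root is imaginary on $(\alpha_n^-,\alpha_n^+)$ and negative for $\alpha<\alpha_n^-$. Thus $0<\Re\beta_n<1$ for $\alpha\in(0,1)$, and
\begin{equation}\label{eq:betan}
\beta_n(\alpha)=n^2\alpha+O(\alpha^2)\quad\text{as }\alpha\to0 .
\end{equation}
Let $\mathcal O$ be a thin neighborhood of $(0,1)$ in the closed upper half plane, with connected interior. We choose it so that $L(\alpha)$ extends holomorphically to it with values near $\R$, and so that $\beta_n(\alpha)\in\Sigma$ there for $n\le N$.

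For $\alpha\in\mathcal O$, $L=L(\alpha)$ and $\cW_n=\cW(L,\beta_n(\alpha))$, we define recursively
\begin{equation}\label{eq:recx}
\begin{aligned}
&u_1=\varphi(\cdot\,;L,\alpha(1-\alpha)),\\
&h_n=\sum_{l=2}^n\frac{f^{(l)}(q_L)}{l!}\sum_{j_1+\dots+j_l=n}u_{j_1}\cdots u_{j_l}&&(2\le n\le N),\\
&u_n=-\cW_n^{-1}\,\mathcal G(L,\beta_n)h_n&&(2\le n\le N-1),
\end{aligned}
\end{equation}
wherever the denominators do not vanish. Finally we set
\[
\gamma(\alpha)=\int_0^\infty h_N\,\varphi(x;L,N^2\alpha(1-\alpha))\,dx .
\]

\begin{lemma}\label{lem:cont}
The following facts hold.
\begin{itemize}
\item[(1)] For $\alpha\in I_N$ the function $\gamma$ is defined, and $\Gamma=0$ if and only if $\gamma(\alpha)=0$.
\item[(2)] If $\gamma$ has infinitely many zeros in $I_N$, then it vanishes at every point of $\mathcal O$ where it is defined.
\end{itemize}
\end{lemma}

\begin{proof}
(1) For $\alpha\in I_N$ and $2\le n\le N-1$ we have $\beta_n\in(1/2,1)$, and $n^2\mu^2$ is not an eigenvalue. So $\cW_n\ne0$. Moreover $\rho^{1/2}\varphi$ and $\rho^{1/2}\chi$ are multiples of $y_0$ and $y_\infty$. Comparing with \eqref{eq:green}, we get
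\[
(\cL-n^2\mu^2)^{-1}(\rho^{-3/2}h)=\rho^{1/2}\,\cW_n^{-1}\mathcal G(L,\beta_n)h .
\]
Write $\xi=c\rho^{1/2}u_1$. By \eqref{eq:rec} and induction, $\phi_{n0}=c^n\rho^{1/2}u_n$ for $n<N$, and $G_n=c^n\rho^{-3/2}h_n$ for $n\le N$. Since $dx=-dr/\rho$, the number $\langle G_N,y_0\rangle$ is a nonzero multiple of $\gamma(\alpha)$. We conclude by \eqref{eq:Gamma}.

(2) The product $\tilde\gamma=\gamma\prod_{n=2}^{N-1}\cW_n^N$ has no denominators. It is a holomorphic function of $(L,\alpha,\beta_2,\dots,\beta_{N-1})$, evaluated along our curve. So it is holomorphic in the interior of $\mathcal O$. It extends holomorphically across $(0,1)$, except at the distinct points $\alpha_n^\pm$, $2\le n\le N-1$. Near each of these it is a holomorphic function of $\sqrt{\alpha-\alpha_n^\pm}$. The closure of $I_N$ is a compact subset of $(0,1)$. So infinitely many zeros would have an accumulation point there, and this forces $\tilde\gamma\equiv0$.
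\end{proof}

\subsection{The limit $\alpha\to0$}

At $(L,\beta)=(0,0)$ we have $\varphi=p$. Since $p$ is even, we also have $\chi=p/p(0)$. So $\cW(0,0)=0$ and
\begin{equation}\label{eq:G00}
\mathcal G(0,0)h=\frac p{p(0)}\int_0^\infty p\,h\,dx .
\end{equation}

\begin{lemma}\label{lem:fold}
As $\alpha\to0^+$ we have $L(\alpha)\to0$, and $\cW_n=(c_*+o(1))(n^2-1)\alpha$ for $n\ge2$, with a constant $c_*>0$.
\end{lemma}

\begin{proof}
For $\beta=0$ we have $\varphi=p_L$, $\chi(0)=1$ and $\chi'(0)=0$. So $\cW(L,0)=p'(L)$, and $\partial_L\cW(0,0)=p''(0)\ne0$. By the implicit function theorem, for small $\alpha$ the function $\cW(\cdot,\alpha)$ has a real zero of size $O(\alpha)$. By the uniqueness in Lemma \ref{lem:curve}, this zero is $L(\alpha)$.

By \eqref{eq:Wr} and \eqref{eq:first}, for any $x>0$,
\[
\cW(0,\beta)=p(x)\chi'(x)-p'(x)\chi(x)-\beta(1-\beta)\int_x^\infty\frac{p\,\chi}{\sinh^2s}\,ds .
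\]
We differentiate at $\beta=0$. The Frobenius expansion gives $\partial_\beta\chi=\log x+O(x^2|\log x|)$ and $\partial_\beta\chi'=x^{-1}+O(x|\log x|)$. Letting $x\to0$ and integrating by parts, we find
\[
c_*:=\partial_\beta\cW(0,0)=\lim_{x\to0}\Big(\frac{p(0)}x-\frac1{p(0)}\int_x^\infty\frac{p^2}{\sinh^2s}\,ds\Big)=-\frac1{p(0)}\int_0^\infty(p^2)'\coth s\,ds .
\]
This is positive, because $p$ decreases on $(0,\infty)$. Finally $\cW_n=\cW(L(\alpha),\beta_n)-\cW(L(\alpha),\alpha)$, and we use \eqref{eq:betan}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:FGR}]
By Lemma \ref{lem:fold}, $\gamma(\alpha)$ is defined for small $\alpha>0$. Set
\[
b_*=-\frac12\int_0^\infty f''(q)\,p^3\,dx=\frac12\int_0^\infty\big(f'(q)\big)'\,p^2\,dx .
\]
By \eqref{eq:pW} the function $f'(q)$ increases on $(0,\infty)$, so $b_*>0$. Define $a_1=1$ and
\begin{equation}\label{eq:an}
a_n=\frac{b_*}{c_*\,p(0)\,(n^2-1)}\sum_{j=1}^{n-1}a_ja_{n-j}\qquad(n\ge2).
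\end{equation}
All the $a_n$ are positive.

We claim that $\alpha^{n-1}u_n\to a_np$ in $\mathcal U$ as $\alpha\to0^+$, for $n\le N-1$. This is clear for $n=1$. Suppose it holds for all indices less than $n$. The terms of $h_n$ with $l$ factors are then $O(\alpha^{l-n})$ in $\mathcal V$. So the quadratic terms dominate, and
\begin{equation}\label{eq:hn}
\alpha^{n-2}h_n\to\frac12f''(q)\,p^2\sum_{j=1}^{n-1}a_ja_{n-j}\quad\text{in }\mathcal V .
\end{equation}
The claim for $n$ now follows from \eqref{eq:recx}, \eqref{eq:G00}, Lemma \ref{lem:fold} and \eqref{eq:an}.

The limit \eqref{eq:hn} holds also for $n=N$, and $\varphi(\cdot\,;L(\alpha),N^2\alpha(1-\alpha))\to p$ in $\mathcal U$. Therefore
\[
\lim_{\alpha\to0^+}\alpha^{N-2}\gamma(\alpha)=-b_*\sum_{j=1}^{N-1}a_ja_{N-j}<0 .
\]
So $\gamma$ does not vanish identically, and we conclude by Lemma \ref{lem:cont}.
\end{proof}

\end{document}
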